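\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{multirow}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{definition}{Definition}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\pos}{\mathrm{pos}}

\begin{document}

\title{Nearly Optimal Universal Steiner Trees for Planar Graphs,\\ and Better Ones for All Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A \emph{universal Steiner tree} of a weighted graph is a rooted spanning tree that connects every set of terminals to the root at a cost close to optimal. Its \emph{stretch} is the worst ratio between the two costs. Busch et al.\ \cite{BCFHHR23} achieved stretch $O(\log^7 n)$ for all $n$-vertex graphs. No better bound was known even for planar graphs, where the lower bound is $\Omega(\log n)$.

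We resolve the planar case up to a $\log\log n$ factor: every planar graph has a universal Steiner tree with stretch $O(\log n\cdot\log\log n)$. The same holds for graphs of bounded genus and of bounded treewidth. For general graphs we reduce the stretch to $O(\log^4 n)$. Both constructions resemble methods that cover a metric by several trees, but produce a single spanning tree.
\end{abstract}

\section{Introduction}

A basic task in network design is to connect a server to a set of clients. When the clients change from one request to the next, it is convenient to fix one tree in advance and to serve each request by the part of that tree which it needs. Jia et al.\ \cite{JLNRS05} introduced universal Steiner trees to measure how much is lost in this way. This paper studies the version of their problem in which the tree must consist of edges of the given graph.

Throughout, $G=(V,E,w)$ is a connected graph with $n\ge2$ vertices, positive edge weights and a root $r\in V$. Its shortest path metric is $d$, and $B(x,\delta)=\{y\in V: d(x,y)\le\delta\}$. A \emph{root path} of a rooted tree is the path from one of its vertices to the root. For a set of terminals $S\ni r$, let $\opt(S)$ be the least weight of a subtree of $G$ containing $S$. For a spanning tree $T$, let $T[S]$ be the union of the root paths of the terminals.

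\begin{definition}[Universal Steiner tree]
A spanning tree $T$ of $G$, rooted at $r$, is a \emph{universal Steiner tree} (UST) with \emph{stretch} $\rho$ if $w(T[S])\le\rho\cdot\opt(S)$ for every $S\subseteq V$ containing $r$.
\end{definition}

If $T$ may join any two vertices $x,y$ by an edge of weight $d(x,y)$, we call it a \emph{metric} UST. A UST yields an algorithm for the online Steiner tree problem. Hence, as observed in \cite{JLNRS05}, the lower bound of Imase and Waxman \cite{IW91} shows that stretch $\Omega(\log n)$ is necessary. Their graphs are series-parallel, so they are planar and have treewidth $2$.

Below we discuss planar graphs and general graphs in turn, giving first the earlier bounds and then ours.

\subsection{Planar Graphs}

Metric USTs of planar graphs are well understood: Busch, LaFortune and Tirthapura \cite{BLT14} obtained the optimal stretch $O(\log n)$. Spanning trees have proved much harder. Busch et al.\ \cite{BDRRS12} obtained stretch $O(\log^{18}n)$ for planar graphs, which was superseded by the $O(\log^7n)$ bound of \cite{BCFHHR23} for all graphs. The latter paper also gives stretch $O(\log n)$ when the doubling dimension or the pathwidth is constant.

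All of these spanning trees come from hierarchies of sparse partitions with strong diameter. Filtser \cite[Section 7.2]{Fil24} points out that nothing better than the general bound is known for planar graphs. He also notes an obstacle to this approach: even trees have no strong sparse partitions substantially better than those of general graphs \cite{Fil20}.

\subsubsection{Our results}

We show that every planar graph has a UST with stretch $O(\log n\cdot\log\log n)$ (Theorem~\ref{thm:planar} and Corollary~\ref{cor:planar}). This determines the optimal stretch for planar graphs to be $(\log n)^{1+o(1)}$. A factor of $\log\log n$ remains between the upper and lower bounds, and we have not been able to remove it.

The construction is deterministic and uses no sparse partitions. It needs only balanced separators made of root paths, so it extends to graphs of bounded genus and of bounded treewidth, with linear dependence on these parameters. Table~\ref{tab:results} lists the bounds.

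\begin{table}[ht]
\centering\small
\begin{tabular}{|l|l|l|}
\hline
Family & Reference & Stretch\\ \hline\hline
\multirow{3}{*}{Planar} & \cite{BDRRS12} & $O(\log^{18}n)$\\ \cline{2-3}
 & \cite{BCFHHR23} & $O(\log^{7}n)$\\ \cline{2-3}
 & \textbf{New} & $O(\log n\cdot\log\log n)$\\ \hline
Euler genus $g$ & \textbf{New} & $O((g+1)\cdot\log n\cdot\log\log n)$\\ \hline
Pathwidth $t$ & \cite{BCFHHR23} & $O(t^8\cdot\log n)$\\ \hline
Treewidth $t$ & \textbf{New} & $O(t\cdot\log n\cdot\log\log n)$\\ \hline
\multirow{3}{*}{General} & \cite{BDRRS12} & $2^{O(\sqrt{\log n})}$\\ \cline{2-3}
 & \cite{BCFHHR23} & $O(\log^{7}n)$\\ \cline{2-3}
 & \textbf{New} & $O(\log^{4}n)$\\ \hline\hline
Series-parallel & \cite{IW91,JLNRS05} & $\Omega(\log n)$\\ \hline
\end{tabular}
\caption{Bounds for universal Steiner trees that are subgraphs of the input graph.}
\label{tab:results}
\end{table}

\subsection{General Graphs}

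For metric USTs, the stretch $O(\log^4n/\log\log n)$ of \cite{JLNRS05} was improved to $O(\log^2n)$ by Gupta, Hajiaghayi and R\"acke \cite{GHR06}. For spanning trees, \cite{BDRRS12} obtained stretch $2^{O(\sqrt{\log n})}$ by a reduction to hierarchical partitions. Suppose that the diameter bound grows by a factor $\gamma$ from one level to the next, and that a ball whose radius is a $1/\alpha$ fraction of that bound meets at most $\tau$ clusters. Their reduction then gives stretch $O(\alpha^2\tau^2\gamma\log n)$. The $O(\log^7n)$ bound of \cite{BCFHHR23} follows from a hierarchy with $\alpha,\tau=O(\log n)$ and $\gamma=O(\log^2n)$.

\subsubsection{Our results}

We show that once $\gamma$ is a large enough multiple of $\log n$, a hierarchy can be turned into a spanning tree at a constant loss: the diameter of each cluster in the tree is at most $5$ times its diameter bound (Theorem~\ref{thm:realize}). We also observe that the hierarchy of \cite{BCFHHR23} can be chosen so that the number of clusters met by a ball is $O(\log n)$ in total over all relevant levels. Together these give a UST with stretch $O(\log^4n)$ for every graph (Theorem~\ref{thm:general}). This narrows the gap for general graphs but does not close it.

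\subsection{Overview of Techniques}

Our constructions share two features with the tree covers of Bartal, Fandina and Neiman \cite{BFN22}. For planar graphs, they hang trees from separator paths, so that the total cost is a sum over the $O(\log n)$ levels of a recursion. For doubling metrics, they cluster bottom-up with wide gaps between scales, so that the lower levels contribute only a small additive error.

\medskip\noindent
\textbf{Separator paths in one tree.}
In \cite{BFN22} each level of the recursion has its own trees. We place the separator paths of all levels in one tree, each path ending on an earlier one. Each component that remains is bordered by $O(1)$ root paths, as in the frames of Thorup \cite{Tho04}. Therefore the terminals of a small ball use only $O(1)$ of the paths that exist when the tree first reaches the ball. It remains to make sure that they get to these paths quickly.

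There are two obvious ways to choose a new path, and neither ensures this. A shortest path to the root may run beside the existing tree for a long distance without joining it. A shortest path to the existing tree joins at once, but the detours can then compound from level to level.

\medskip\noindent
\textbf{Tolls.}
At each level we add a toll to every edge outside the current tree, and we choose the new paths as cheapest paths to the root. Old paths stay cheapest, and become more attractive with time. Giving preference to edges already chosen is a familiar device; petal decomposition \cite{AN19}, for example, shortens selected paths. The new ingredient is the form of the toll. At distance $h$ from the tree it is $h^{-\beta}$ per unit length, with $\beta\approx1/\log\log n$. This is nearly constant over any polylogarithmic range of distances, which prevents long detours. It also decays fast enough that each level affects, in effect, only $O(\log\log n)$ distance scales around a point.

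\medskip\noindent
\textbf{From hierarchies to trees.}
Inside a cluster we connect the subclusters by pieces of shortest paths, so that each subcluster meets just one piece. An argument modeled on the analysis of Luby's algorithm \cite{Lub86,MRSZ11} lets us do so with only $O(\log n)$ changes of piece on every route. The gap between scales then absorbs the cost of these changes.

\subsection{Related Work}

Systems of paths that meet each cluster once were used by Chang et al.\ \cite{CCLST25} to build spanning tree covers of doubling graphs. Our Lemma~\ref{lem:tracks} provides such a system in any graph. It is a variant of the cluster aggregation theorem of \cite{BCFHHR23}, which has the same $O(\log n)$ additive loss but does not ask that each cluster meet only one path.

If the tree may be random and the terminals are fixed in advance, expected stretch $O(\log n)$ follows from probabilistic tree embeddings; see \cite{FRT04} for metrics and the recent preprint \cite{Haj26} for spanning trees. A UST has to serve all terminal sets at once.

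\subsection{Organization}

Section~\ref{sec:planar} treats planar graphs, bounded genus and bounded treewidth. Section~\ref{sec:realize} converts hierarchical partitions into spanning trees, and Section~\ref{sec:general} applies this to general graphs. Section~\ref{sec:open} lists open problems.

\section{Universal Steiner Trees for Planar and Bounded Treewidth Graphs}\label{sec:planar}

In this section we construct nearly optimal USTs for graphs that can be separated by few root paths.

\begin{definition}
A graph $G$ is \emph{$k$-root-path separable} if the following holds for every connected minor $H$ of $G$, every rooted spanning tree $F$ of $H$, and every $W\subseteq V(H)$. There are at most $k$ root paths of $F$ such that, after deleting their vertices from $H$, every component contains at most $|W|/2$ vertices of $W$.
\end{definition}

The next lemma is a form of well-known separator theorems \cite{LT79,RS86,Epp03,Tho04}. A proof of this form appears in Appendix~\ref{app:separators}.

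\begin{lemma}\label{lem:separators}
Graphs of Euler genus $g$ are $(2g+3)$-root-path separable. Graphs of treewidth $t$ are $(t+1)$-root-path separable.
\end{lemma}

\begin{theorem}\label{thm:planar}
Every $k$-root-path separable graph on $n$ vertices has, for every choice of root, a UST with stretch $O(k\cdot\log n\cdot\log\log n)$.
\end{theorem}

We compare with the optimum only through the following observation, which is obtained by walking around an optimal tree and recording the times of first visits.

\begin{observation}\label{obs:tour}
Let $S\supsetneq\{r\}$ and $L=2\,\opt(S)$. The terminals can be given distinct positions $\pos(y)\in[0,L)$ so that $\pos(r)=0$ and $d(y,y')\le|\pos(y)-\pos(y')|$ for all $y,y'\in S$.
\end{observation}

\subsection{Constructing the Tree}

Let $J=\max\{4,\lceil\log_2n\rceil\}$ and $\beta=1/\log_2J$, so that $\beta\le1/2$ and $J^\beta=2$. We build subtrees
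\[
\{r\}=T_0\subseteq T_1\subseteq\dots\subseteq T_J=T .
\]
A \emph{region} of level $j$ is the vertex set $R$ of a component of $G-V(T_j)$. We write $N(R)\subseteq V(T_j)$ for its set of neighbors.

Given $T_j$, let $h_j(v)=d(v,V(T_j))$. This function is $1$-Lipschitz in $v$ and non-increasing in $j$. For an edge $e=uv$ put
\[
h_j(e)=w(e)+\min\{h_j(u),h_j(v)\}\ \ge\ \max\{h_j(u),h_j(v)\}.
\]
The \emph{toll} $p_j$ and the \emph{price} $c_j$ of an edge are
\[
p_j(e)=\begin{cases}0& e\in E(T_j),\\ w(e)\cdot h_j(e)^{-\beta}&\text{otherwise,}\end{cases}
\qquad\qquad c_j=p_0+\dots+p_j .
\]
Both extend to paths by summation. Prices are positive because $T_0$ has no edges. Let $\pi_j(v)$ be the least $c_j$-price of a path from $v$ to $r$, and set $c_{-1}=0$ and $\pi_{-1}=0$. The words \emph{length} and \emph{distance} always refer to the original weights $w$.

We maintain two invariants.
\begin{enumerate}
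\item[(I1)] Every root path of $T_j$ is a cheapest path to $r$ under $c_{j-1}$.
\item[(I2)] Every region $R$ of level $j$ has $|R|\le(n-1)/2^j$, and $N(R)$ is covered by $20k$ root paths of $T_j$.
\end{enumerate}
Both hold for $j=0$. Suppose they hold for some $j<J$. Since $p_j$ vanishes on $T_j$, the root paths of $T_j$ are also cheapest under $c_j$. We can therefore extend $T_j$ to a spanning tree $F_j$ all of whose root paths are cheapest under $c_j$. We obtain $T_{j+1}$ by adding to $T_j$, for every region of level $j$, the root paths given by the next lemma.

\begin{lemma}\label{lem:split}
Let $R$ be a region of level $j$. There are at most $5k$ vertices of $R$ such that, after their root paths in $F_j$ are added to $T_j$, every component $R'$ of the rest of $R$ has $|R'|\le|R|/2$, and $N(R')$ is covered by $20k$ root paths of the enlarged tree.
\end{lemma}
\begin{proof}
Let $q=20k$, and let $A\subseteq T_j$ be a union of at most $q$ root paths that covers $N(R)$. Whenever a vertex has two or more children in $A$, delete the edges to its children. This breaks $A$ into paths, which we call \emph{segments}. The lowest vertex of a segment is a leaf or a branching vertex of $A$, so there are at most $2q-1$ segments.

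The set $R\cup V(A)$ is closed under taking parents in $F_j$. Let $H$ be obtained from $G[R\cup V(A)]$ by contracting every segment, and let $F$ be the rooted spanning tree of $H$ induced by $F_j$. A root path of $F$ consists of a possibly empty part in $R$, followed by a segment and all the segments above it. These segments together form one root path of $T_j$.

Apply separability to $H$ and $F$, once with $W=R$ and once with $W$ the set of segments. Now every component has at most $q$ segments, and at most three components have more than $q/2$. For each of these, apply separability to $H$ and $F$ once more, with $W$ its set of segments. In total we delete at most $5k$ root paths of $F$. Every remaining component has at most $|R|/2$ vertices of $R$ and at most $q/2$ segments.

Choose the first vertices of those deleted paths that start in $R$. Each $R'$ lies in a remaining component of $H$. A neighbor of $R'$ lies either in a segment of that component or on a deleted path. A segment is covered by one root path of the enlarged tree, and a deleted path by two. The total is at most $q/2+10k=20k$.
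\end{proof}

The root path in $F_j$ of a vertex of $R$ stays in $R$ until it reaches $T_j$, and then follows $T_j$. Thus different regions do not interfere, and (I2) holds for $j+1$. So does (I1), since $T_{j+1}\subseteq F_j$. By (I2) there are no regions of level $J$, so $T$ is a spanning tree. Let $P_v$ denote the root path of $v$ in $T$. We will use the following two consequences of the construction.

\begin{observation}\label{obs:basic}\leavevmode
\begin{enumerate}
\item[(a)] If $v\in V(T_j)$, then $c_m(P_v)=\pi_m(v)=\pi_{j-1}(v)$ for all $j-1\le m\le J-1$.
\item[(b)] If $R$ is a region of level $j$, then $N(R)\cup(R\cap V(T_{j+1}))$ is covered by $25k$ root paths of $T$.
\end{enumerate}
\end{observation}

\subsection{Bounding the Detours}

Let $\Lambda_i(y)$ be the length of $P_y$ from $y$ to its first vertex in $T_i$. We bound it by showing that $\pi_j(y)$ cannot grow much once the tree is close to $y$. We begin with a crude estimate for one level.

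\begin{claim}\label{clm:crude}
For every vertex $v$ and $0\le j<J$, we have $\pi_j(v)-\pi_{j-1}(v)\le4J\cdot h_j(v)^{1-\beta}$.
\end{claim}
\begin{proof}
Let $Q$ be a shortest path from $v$ to a nearest vertex $z$ of $T_j$. Let $e$ be an edge of $Q$, and let $u$ be its endpoint farther from $z$. For $i\le j$ we have $h_i(e)\ge h_j(u)=d(u,z)$. Hence
\[
p_i(Q)\le\int_0^{h_j(v)}s^{-\beta}\,ds\le2h_j(v)^{1-\beta},
\]
and $c_{j-1}(Q)\le c_j(Q)\le2J\cdot h_j(v)^{1-\beta}$. By Observation~\ref{obs:basic}(a),
\[
\pi_j(v)\le c_j(Q)+\pi_j(z)=c_j(Q)+\pi_{j-1}(z)\le c_j(Q)+c_{j-1}(Q)+\pi_{j-1}(v).\qedhere
\]
\end{proof}

A short path can be expensive if it runs very close to the tree. The next claim shows that $\pi_m$ nevertheless changes slowly along it.

\begin{claim}\label{clm:smooth}
Let $-1\le m<J$ and $t>0$. If $d(x,y)\le t$ and $h_j(x)>0$ for all $0\le j\le m$, then
\[
|\pi_m(x)-\pi_m(y)|\le15\,t\sum_{j=0}^{m}h_j(x)^{-\beta}.
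\]
\end{claim}
\begin{proof}
Let $v_0,\dots,v_s$ be a shortest path between $x$ and $y$, in either direction. It suffices to bound $\pi_m(v_0)-\pi_m(v_s)$ from above. Put $\epsilon=t/J$. As we move along the path, we discard a level as soon as its tree is within distance $\epsilon$.

Formally, let $m_{-1}=m$. For $0\le a<s$, let $m_a$ be the largest $j\in\{0,\dots,m\}$ such that $h_j$ exceeds $\epsilon$ at all of $v_0,\dots,v_a$, or $-1$ if there is none. The sequence $m_a$ is non-increasing. Since $\pi_m(v_s)\ge\pi_{m_{s-1}}(v_s)$,
\begin{align*}
\pi_m(v_0)-\pi_m(v_s)
&\le\sum_{a=0}^{s-1}\big(\pi_{m_{a-1}}(v_a)-\pi_{m_a}(v_a)\big)+\sum_{a=0}^{s-1}\big(\pi_{m_a}(v_a)-\pi_{m_a}(v_{a+1})\big)\\
&\le\sum_{a=0}^{s-1}\ \sum_{m_a<j\le m_{a-1}}\big(\pi_j(v_a)-\pi_{j-1}(v_a)\big)+\sum_{a=0}^{s-1}\ \sum_{0\le j\le m_a}p_j(v_av_{a+1}).
\end{align*}

Fix a level $j\le m$. It occurs at most once in the first double sum, and then $h_j(v_a)\le\epsilon$. By Claim~\ref{clm:crude} that term is at most $4J\epsilon^{1-\beta}=8t^{1-\beta}$. Whenever $j$ occurs in the second double sum we have $h_j(v_av_{a+1})\ge h_j(v_a)>\epsilon$, so those terms add up to at most $t\epsilon^{-\beta}=2t^{1-\beta}$.

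If $h_j(x)\le2t$, the total for level $j$ is thus at most $10t^{1-\beta}\le15\,t\,h_j(x)^{-\beta}$. If $h_j(x)>2t$, then $h_j\ge h_j(x)/2>\epsilon$ on the whole path. In this case $j$ occurs only in the second double sum, and contributes at most $t\,(h_j(x)/2)^{-\beta}\le 2\,t\,h_j(x)^{-\beta}$.
\end{proof}

Define $\varphi(0)=0$ and $\varphi(u)=\min\{u^{1-\beta},u^{-\beta}\}$ for $u>0$. Note that $\varphi\le1$.

\begin{lemma}\label{lem:detour}
If $\delta>0$ and $h_i(y)\le\delta$, then
\[
\Lambda_i(y)\le O(\delta)\cdot\sum_{j=0}^{J-1}\varphi\big(h_j(y)/\delta\big).
\]
\end{lemma}
\begin{proof}
Denote the sum by $\Gamma$. We may assume $y\notin V(T_i)$, and hence $i<J$. Every edge $e$ of $P_y$ before its first vertex in $T_i$ lies outside $T_i$ and has $h_i(e)\le\Lambda_i(y)$. Therefore $p_i(P_y)\ge\Lambda_i(y)^{1-\beta}$, and by Observation~\ref{obs:basic}(a),
\begin{equation}\label{eq:lower}
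\pi_{J-1}(y)=c_{J-1}(P_y)\ge c_{i-1}(P_y)+p_i(P_y)\ge\pi_{i-1}(y)+\Lambda_i(y)^{1-\beta}.
\end{equation}

For $t>0$ let $m(t)$ be the largest $j$ with $h_j(y)>t$, or $-1$ if there is none. There is a vertex $z$ of $T_{m(t)+1}$ with $d(y,z)\le t$, and it satisfies $\pi_{m(t/2)}(z)=\pi_{m(t)}(z)$. Applying Claim~\ref{clm:smooth} to $y$ and $z$, once with $m(t)$ and once with $m(t/2)$, gives
\[
\pi_{m(t/2)}(y)-\pi_{m(t)}(y)\le30\,t\sum_{j:\,h_j(y)>t/2}h_j(y)^{-\beta}.
\]
Sum this over $t=\delta,\delta/2,\delta/4,\dots$. We have $m(\delta)\le i-1$. For small $t$ the vertex $y$ belongs to $T_{m(t)+1}$, so $\pi_{m(t)}(y)=\pi_{J-1}(y)$. For a fixed $j$, the values $t<2h_j(y)$ add up to at most $4\min\{\delta,h_j(y)\}$. Hence
\[
\pi_{J-1}(y)-\pi_{i-1}(y)\le120\sum_{j:\,h_j(y)>0}\min\{\delta,h_j(y)\}\cdot h_j(y)^{-\beta}=120\,\delta^{1-\beta}\,\Gamma .
\]
Together with \eqref{eq:lower} this yields $\Lambda_i(y)\le\delta\cdot(120\,\Gamma)^{1/(1-\beta)}$. Finally $\Gamma\le J$, so $(120\,\Gamma)^{\beta/(1-\beta)}\le(120J)^{2\beta}\le480$.
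\end{proof}

\subsection{Bounding the Stretch}

Fix a terminal set $S\supsetneq\{r\}$, and take $L$ and the positions from Observation~\ref{obs:tour}. Repeatedly halving $[0,L)$ gives the dyadic intervals; those of \emph{depth} $s$ have length $L/2^s$. Let $S_I$ be the set of terminals with position in $I$. We consider only intervals with $S_I\neq\emptyset$. For such an interval define
\[
\lambda_j(I)=|I|\cdot\max_{y\in S_I}\varphi\!\left(\frac{h_j(y)}{2|I|}\right),\qquad\qquad\lambda(I)=\sum_{j=0}^{J-1}\lambda_j(I)\le J\cdot|I| .
\]

\begin{claim}\label{clm:leaders}
Every dyadic interval $I$ has a set of at most $25k$ \emph{leaders} in $S_I$ with the following property. For every $y\in S_I$, the part of $P_y$ outside the root paths of the leaders has length $O(\lambda(I))$.
\end{claim}
\begin{proof}
Fix $x\in S_I$, so that $S_I\subseteq B(x,|I|)$. Let $i$ be the first level with $h_i(x)\le|I|$. For $y\in S_I$ call the first vertex of $P_y$ in $T_i$ its \emph{entry}. Since $h_i(y)\le2|I|$, Lemma~\ref{lem:detour} shows that $P_y$ reaches the entry within length $O(\lambda(I))$.

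If $i=0$, every entry is $r$ and we need no leaders. Otherwise $B(x,|I|)$ is connected and avoids $T_{i-1}$, so it lies in a region $R$ of level $i-1$. A path can leave $R$ only through $N(R)$, so all entries lie in $N(R)\cup(R\cap V(T_i))$. By Observation~\ref{obs:basic}(b) they are covered by $25k$ root paths. On each of these paths that contains an entry, take the entry farthest from $r$, and choose a terminal with that entry as a leader. Every entry now lies on the root path of a leader.
\end{proof}

\begin{claim}\label{clm:sum}
For each $0\le j<J$, the sum of $\lambda_j(I)$ over the dyadic intervals of depth at most $J$ is $O(L\log J)$.
\end{claim}
\begin{proof}
Let $M_I=\max_{y\in S_I}h_j(y)$. Intervals with $M_I=0$ contribute nothing. Say that an interval, of any depth, has \emph{type} $a\in\mathbb Z$ if $2^a<M_I/|I|\le2^{a+1}$.

Let $I$ have type $a\ge2$. Every $y\in S_I$ has $h_j(y)\ge M_I-|I|\ge\frac34M_I$, so $\lambda_j(I)\le2^{-(a-2)\beta}|I|$. If $I'\subseteq I$ has the same type, then $2^{a+1}|I'|\ge M_{I'}>\frac34\cdot2^a|I|$, so $|I'|>\frac38|I|$. Hence no point lies in more than two intervals of type $a$, and these intervals have total length at most $2L$.

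Let $I$ have type $a<2$. Then $\lambda_j(I)\le2^{a(1-\beta)}|I|$. Take a terminal attaining $M_I$, and the dyadic interval of length $2^{a-2}|I|$ that contains its position. This interval has type $2$, and together with $a$ it determines $I$. So the intervals of type $a$ have total length at most $2^{3-a}L$.

Finally, all intervals of depth at most $J$ have total length at most $(J+1)L$. The sum in the claim is therefore at most $L$ times
\[
\sum_{a\ge2}2\cdot2^{-(a-2)\beta}+\sum_{-\log_2J\le a<2}8\cdot2^{-a\beta}+\sum_{a<-\log_2J}(J+1)\,2^{a(1-\beta)} .
\]
Since $J^\beta=2$, the three sums are $O(1/\beta)$, $O(\log J)$ and $O(1)$, respectively.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
We assemble $T[S]$ from the top interval $I_0=[0,L)$ downwards. Every terminal has $h_0(y)\le L$, so by Lemma~\ref{lem:detour} with $i=0$ and $\delta=2L$, its entire root path has length $O(\lambda(I_0))$. Start with the root paths of the leaders of $I_0$, at cost $O(k\lambda(I_0))$.

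Next, go through the intervals $I$ of depth less than $J$ in order of depth, and add the root paths of the leaders of the two halves of $I$. The root paths of the leaders of $I$ are already present, so by Claim~\ref{clm:leaders} this costs $O(k\lambda(I))$.

At the end add the root paths of all terminals. Each terminal lies in an interval of depth $J$, and so costs $O(JL/2^J)=O(JL/n)$. By Claim~\ref{clm:sum},
\[
w(T[S])\le O(k)\sum_{j=0}^{J-1}\ \sum_{I\text{ of depth}<J}\lambda_j(I)+O(JL)=O(k\cdot J\log J)\cdot\opt(S).\qedhere
\]
\end{proof}

Combining the theorem with Lemma~\ref{lem:separators}, we obtain the following.

\begin{corollary}\label{cor:planar}
Every $n$-vertex planar graph has a UST with stretch $O(\log n\cdot\log\log n)$. Graphs of Euler genus $g$ have one with stretch $O((g+1)\log n\cdot\log\log n)$, and graphs of treewidth $t$ have one with stretch $O(t\log n\cdot\log\log n)$.
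\end{corollary}

\section{Spanning Trees from Hierarchical Partitions}\label{sec:realize}

In this section we show that a hierarchical partition with logarithmic gaps can be realized by a spanning tree. The \emph{strong diameter} of a cluster $C\subseteq V$ is the diameter of the induced graph $G[C]$.

\begin{definition}[Strong hierarchy]
A \emph{strong hierarchy} with bounds $\Delta_0,\dots,\Delta_s$ is a sequence $\mathcal C_0,\dots,\mathcal C_s$ of partitions of $V$, each refining the next. The partition $\mathcal C_0$ consists of singletons, $\mathcal C_s=\{V\}$, and every cluster of $\mathcal C_i$ has strong diameter at most $\Delta_i$.
\end{definition}

Let $b=\lceil32\ln n\rceil+1$.

\begin{theorem}\label{thm:realize}
Suppose $G$ has a strong hierarchy with $\Delta_{i}\ge4(b+1)\Delta_{i-1}$ for all $i\ge1$. Then $G$ has a spanning tree $T$ such that $d_T(x,y)\le5\Delta_i$ whenever $x$ and $y$ lie in the same cluster of $\mathcal C_i$.
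\end{theorem}

The proof rests on a combinatorial lemma, which we will use again in Section~\ref{sec:general}.

\begin{lemma}\label{lem:tracks}
Let the vertices of a graph be partitioned into at most $n$ clusters. Some clusters, possibly none, are given \emph{rank} $0$. For every other cluster $C$, let $P_C$ be a path that starts in $C$. Then there is a set of nonempty prefixes of these paths, called \emph{tracks}, each with a rank in $\{1,\dots,b\}$, such that:
\begin{enumerate}
\item[(a)] Clusters of rank $0$ meet no track. Every other cluster meets exactly one track, and we give it the rank of that track.
\item[(b)] If a track is a proper prefix of its path, then the next vertex of the path lies in a cluster of smaller rank.
\end{enumerate}
\end{lemma}
\begin{proof}
We work in rounds $1,\dots,b$. At the start of a round, take for each $P_C$ its longest prefix that lies in unranked clusters, and keep the nonempty prefixes. Two of them are adjacent in the \emph{conflict graph} if they meet a common cluster. We choose an independent set of prefixes and make them tracks. These tracks, and the clusters they meet, get the number of the round as their rank. This guarantees (b), and that no cluster meets two tracks. Prefixes only shrink, so no new conflicts appear.

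Suppose the conflict graph has $m>0$ edges. We claim that some choice destroys at least $m/16$ of them. Order the prefixes uniformly at random, and choose those that precede all their neighbors. Let $\deg P$ be the degree of a prefix $P$. For a neighbor $Q$ of $P$, let $E_{P,Q}$ be the event that $Q$ comes first in the union of the neighborhoods of $P$ and $Q$. It has probability at least $1/(\deg P+\deg Q)$, and implies that $Q$ is chosen. For a fixed $P$ these events are disjoint.

The \emph{contact} of $Q$ on $P$ is the first vertex of $P$ whose cluster meets $Q$. List the neighbors of $P$ by their contacts, from latest to earliest. If the $a$-th neighbor on the list is chosen, then $P$ is cut before that contact, and loses its conflicts with the first $a$ neighbors on the list.

Assign each edge to an endpoint of maximum degree, and let $a_P$ be the number of edges assigned to $P$. The events $E_{P,Q}$ of these edges have probability at least $1/(2\deg P)$. So the expected number of destroyed edges at a non-isolated $P$ is at least
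\[
\frac{1+2+\dots+a_P}{2\deg P}\ge\frac{a_P^2}{4\deg P}.
\]
Since $\sum_Pa_P=m$ and $\sum_P\deg P=2m$, the Cauchy--Schwarz inequality shows that these bounds add up to at least $m/8$. Each edge is counted at most twice, which proves the claim.

Initially $m<n^2$, so no conflicts remain after $b-1$ rounds. In round $b$ we choose all remaining prefixes. Every unranked cluster $C$ has a nonempty prefix of $P_C$, so it is ranked in this round.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realize}]
We describe a recursive procedure. Its input is a cluster $C\in\mathcal C_i$ and a nonempty set $Z\subseteq C$. It gives every vertex of $C\setminus Z$ a parent, which is a neighbor in $C$, so that following parents from any vertex of $C$ leads to $Z$ within length $2\Delta_i$. For $i=0$ there is nothing to do.

For $i\ge1$, consider the clusters of $\mathcal C_{i-1}$ inside $C$. Give rank $0$ to those that meet $Z$. For each of the others, take a shortest path in $G[C]$ from one of its vertices to $Z$, and apply Lemma~\ref{lem:tracks}. Every path ends in a cluster of rank $0$, so every track is a proper prefix. Let the parent of a vertex on a track be the next vertex of the corresponding path. Then recurse on each subcluster $C'$ with the set $Z'$, where $Z'=C'\cap Z$ if $C'$ has rank $0$, and otherwise $Z'$ is the intersection of $C'$ with its track.

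Follow parents from a vertex $x\in C$. We first move inside a subcluster $C'$ and reach $Z'$ within length $2\Delta_{i-1}$. If $C'$ has rank $0$, we are in $Z$. Otherwise we follow a track to its end, and step into a subcluster of smaller rank. So there are at most $b+1$ moves inside subclusters, of total length at most $2(b+1)\Delta_{i-1}$. On the rest of the route, the distance to $Z$ in $G[C]$ decreases by exactly the length traveled. The whole route thus has length at most
\[
d_{G[C]}(x,Z)+4(b+1)\Delta_{i-1}\le2\Delta_i .
\]

Running the procedure on $(V,\{r\})$ produces a spanning tree $T$. Consider a call $(C,Z)$ with $C\in\mathcal C_i$. By induction on the recursion, either $Z=\{r\}$ or $Z$ lies on a single track. That track is a path of $T$, and it is a shortest path in $G[\hat C]$ for some cluster $\hat C\supseteq C$. So any $z,z'\in Z$ satisfy $d_T(z,z')\le d_{G[C]}(z,z')\le\Delta_i$. For $x,y\in C$ we conclude that $d_T(x,y)\le2\Delta_i+\Delta_i+2\Delta_i$.
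\end{proof}

\section{Universal Steiner Trees for General Graphs}\label{sec:general}

In this section we apply Theorem~\ref{thm:realize} to a random hierarchy. The construction follows \cite{BCFHHR23}: draw exponential shifts as in \cite{MPX13,Fil20}, and round the resulting partition to the clusters of the previous level. We give the details because we need to bound the sparsity of many levels together.

Let $\alpha=4\ln n+14$. Let $u_0$ be half the least edge weight, and put $\Delta_i=\alpha u_i$ and $u_{i+1}=b\Delta_i$. Given a hierarchy, let $\tau_i(x)$ be the number of clusters of $\mathcal C_i$ that meet $B(x,u_i)$. For $y\neq r$, let $W_y$ be the set of levels $i$ with $d(y,r)/n\le u_i\le2n\cdot d(y,r)$.

\begin{lemma}\label{lem:hierarchy}
There is a strong hierarchy with bounds $\Delta_i$ such that:
\begin{enumerate}
\item[(a)] $\tau_i(r)=1$ for every level $i$;
\item[(b)] $\sum_{i\in W_y}\tau_i(x)=O(\log n)$ for all vertices $x$ and $y\ne r$.
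\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal C_0$ consist of singletons, so that $\tau_0(x)=1$ for all $x$. We now build $\mathcal C_i$ from $\mathcal C_{i-1}$. Write $u=u_i$.

\medskip\noindent\textbf{Construction.}
For $c\neq r$ draw independent exponential variables $\xi_c$ with mean $u$, conditioned on all of them being at most $2u\ln n$. This event has probability at least $1/2$. Set $\xi_r=2u\ln n+5u$. The variables of different levels are independent. Define
\[
f_v(c)=d(v,c)-\xi_c,\qquad\qquad f(v)=\min_{c\in V}f_v(c).
\]
The function $f$ is $1$-Lipschitz and non-positive. For each $C\in\mathcal C_{i-1}$ pick $v\in C$, and let $P_C$ be a shortest path from $v$ to a vertex $c$ minimizing $f_v$. The same $c$ is a minimizer at every vertex of $P_C$. So $f$ decreases along $P_C$ by exactly the length traveled, and $f(c)=-\xi_c$.

Apply Lemma~\ref{lem:tracks} with no clusters of rank $0$, and process the tracks in order of rank. A track that is an entire path starts a new cluster of $\mathcal C_i$, whose \emph{center} is the last vertex of the track. Any other track joins the new cluster containing the next vertex of its path. In both cases the track brings along all the clusters of $\mathcal C_{i-1}$ that it meets. Tracks are disjoint, so the centers are distinct.

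\medskip\noindent\textbf{Analysis.}
Let $v$ belong to a new cluster with center $c$. We can walk from $v$ to $c$ inside this cluster, alternately moving within a cluster of $\mathcal C_{i-1}$ to its track, and following that track. The moves of the first kind have total length at most $b\Delta_{i-1}=u$. If the walk has length $\ell$, then $-\xi_c=f(c)\le f(v)-\ell+2u$. Hence
\[
\ell\le\xi_c+2u\le(2\ln n+7)u\qquad\text{and}\qquad f_v(c)\le \ell-\xi_c\le f(v)+2u .
\]
The first inequality shows that the strong diameter is at most $\Delta_i$. The second shows that if the cluster meets $B(x,u)$, then
\begin{equation}\label{eq:near}
f_x(c)\le f(x)+4u .
\end{equation}
For $x=r$ and $c\ne r$ we have $f_r(c)\ge-2u\ln n=f(r)+5u$, which proves (a). In particular $\mathcal C_i=\{V\}$ once $u_i\ge\max_vd(v,r)$, and we stop there.

Let $Y_i(x)$ be the number of vertices $c\ne r$ with $f_x(c)\le\min_{c'\neq r}f_x(c')+4u$. By \eqref{eq:near}, $\tau_i(x)\le1+Y_i(x)$. We bound $Y_i(x)$ by the order statistics argument of \cite{MPVX15}, first without the conditioning on the largest shift. Let $0\le a\le n-2$. Condition on which $a$ vertices $c\ne r$ have the smallest values $f_x(c)$, and on the shifts of all other vertices. This fixes the next smallest value $\mu$. The remaining $a$ shifts are independent, and $\xi_c$ is conditioned only to exceed $d(x,c)-\mu$. By memorylessness, each satisfies $\mu-f_x(c)\le4u$ with probability at most $1-e^{-4}$. All of them must do so if $Y_i(x)>a$. Restoring the conditioning at most doubles the probability, so
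\[
\Pr[Y_i(x)>a]\le2\,(1-e^{-4})^a\qquad\text{for all integers } a\ge0.
\]

It follows that $\mathbb E\,e^{Y_i(x)/100}$ is bounded by an absolute constant. The variable $Y_i(x)$ depends only on the shifts of level $i$, so for a fixed $x$ these variables are independent. Since $|W_y|=O(\log n)$, Markov's inequality applied to the exponential of their sum shows that (b) fails for a given pair $x,y$ with probability at most $n^{-3}$, provided its constant is large enough. A union bound over the pairs completes the proof.
\end{proof}

\begin{theorem}\label{thm:general}
Every connected weighted graph on $n$ vertices has, for every choice of root, a UST with stretch $O(\log^4n)$.
\end{theorem}
\begin{proof}
Take the hierarchy of Lemma~\ref{lem:hierarchy}. Its ratio $\Delta_i/\Delta_{i-1}=\alpha b$ is at least $4(b+1)$, so Theorem~\ref{thm:realize} gives a spanning tree $T$. Fix $S\supsetneq\{r\}$, and take $L$ and the positions from Observation~\ref{obs:tour}.

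Let $N_i$ be the number of clusters of $\mathcal C_i$ that meet $S$. Give each such cluster a representative terminal; for $i\ge1$, choose it among the representatives of its subclusters. Connect in $T$ the representative of each cluster to that of its parent cluster. The union of these paths contains $T[S]$. At level $i$ at most $N_i-1$ of them are nontrivial, and each has length at most $5\Delta_{i+1}=5\alpha^2b\,u_i$. Thus
\begin{equation}\label{eq:cost}
w(T[S])\le5\alpha^2b\sum_i(N_i-1)\,u_i .
\end{equation}

If $u_i\ge L$, then $S\subseteq B(r,u_i)$, and $N_i=1$ by Lemma~\ref{lem:hierarchy}(a). The levels with $u_i<L/n$ contribute at most $2L$ to the sum, because $N_i\le n$. Let $y$ be a terminal farthest from $r$. Then $d(y,r)\le L\le2n\cdot d(y,r)$, so all remaining levels lie in $W_y$.

For $\theta\in[0,2L)$, let $x(\theta)$ be the terminal with the largest position not exceeding $\theta$. Fix a remaining level $i$. A terminal $z$ lies in $B(x(\theta),u_i)$ for every $\theta\in[\pos(z),\pos(z)+u_i)$. So each cluster that meets $S$ is counted by $\tau_i(x(\theta))$ on a set of $\theta$ of measure at least $u_i$, which gives
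\[
N_i\,u_i\le\int_0^{2L}\tau_i(x(\theta))\,d\theta .
\]
By Lemma~\ref{lem:hierarchy}(b), the remaining levels contribute $O(L\log n)$ in total. Substituting in \eqref{eq:cost}, we get $w(T[S])=O(\alpha^2b\log n)\cdot L=O(\log^4n)\cdot\opt(S)$.
\end{proof}

\section{Open Problems}\label{sec:open}

Three questions remain.
\begin{enumerate}
\item Planar graphs: is stretch $O(\log n)$ possible? The extra factor in Theorem~\ref{thm:planar} is $1/\beta$. With a constant $\beta$, the bound of Lemma~\ref{lem:detour} would no longer be linear in the number of levels.
\item Minor-free graphs: is there a UST with stretch $(\log n)^{1+o(1)}$? Theorem~\ref{thm:planar} does not cover them, since a grid with an apex is not $O(1)$-root-path separable. Our best bound for them is the $O(\log^4n)$ of Theorem~\ref{thm:general}.
\item General graphs: can a spanning tree match the stretch $O(\log^2n)$ of the metric UST of \cite{GHR06}?
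\end{enumerate}

\appendix
\section{Proof of Lemma~\ref{lem:separators}}\label{app:separators}

Neither parameter increases when taking minors. So let $H$ be a connected graph with at least one edge and with treewidth at most $t$ or Euler genus at most $g$. Let $F$ be a rooted spanning tree of $H$, and let $W\subseteq V(H)$.

In the first case, some bag of a tree decomposition of width $t$ separates $H$ into components with at most $|W|/2$ vertices of $W$ each \cite{RS86}. Take the root paths of the at most $t+1$ vertices of that bag.

In the second case, take a cellular embedding of $H$ in a surface of Euler genus at most $g$. Put a new vertex in each face and join it to all corners of the face, so that all faces become triangles. Add each new vertex to $F$ as a leaf. Root paths of the enlarged tree restrict to root paths of the original tree, so it suffices to separate the enlarged graph.

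The \emph{boundary} of a set of faces consists of the edges with exactly one side in the set. Every vertex has even degree in a boundary, so no nonempty boundary is contained in $F$. Hence the dual graph has a spanning tree $D$ that uses only duals of edges outside $F$. By Euler's formula, at most $g$ edges are used by neither $F$ nor $D$; call them \emph{extra}. Assign each vertex of $W$ to one incident face. Choose a face $\sigma$ such that every component of $D-\sigma$ is assigned at most $|W|/2$ vertices. Delete the root paths of the three corners of $\sigma$ and of the endpoints of the extra edges. These are at most $2g+3$ paths.

Let $D'$ be a component of $D-\sigma$. Every edge of its boundary that is not in $F$ is extra or lies on $\sigma$. The boundary is the sum modulo $2$ of the fundamental cycles of these edges, so all its vertices were deleted. It follows that all faces incident to a surviving vertex lie in one component of $D-\sigma$. Adjacent vertices share a face, so the same holds for all faces incident to a surviving component. Such a component therefore contains at most $|W|/2$ vertices of $W$. \qed

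\end{document}
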